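\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\Err}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Es}{Es}

\begin{document}
\title{\bf Critical dynamics at the stabilizability transition of the two-dimensional abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\footnotesize
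{\bf Abstract:} We perturb the stationary state of the abelian sandpile on $\Z^2$ by independent heights of mean $\eps$ and let it evolve without further driving. We determine the number of topplings at a typical site, up to subpolynomial factors, as a joint function of time, volume and $\eps$. At the critical density, a site topples $t^{8/13+o(1)}$ times up to time $t$. The characteristic length diverges as $|\eps|^{-1}$ and the characteristic time as $|\eps|^{-13/8}$. The self-organized state is thus the critical point of a continuous phase transition with dynamical exponent $13/8$. The exponents are the same for parallel and for random sequential toppling, and for a class of product initial measures.
\end{quote}

\section{Introduction}

The abelian sandpile \cite{BTW,Dhar} gains sand in the bulk, loses sand at the boundary, and becomes critical although no parameter is adjusted. Dickman, Mu\~noz, Vespignani and Zapperi \cite{DMVZ} proposed that the resulting state is the critical point of a conventional phase transition in a closed system, with the density as control parameter. Fey-den Boer and Redig \cite{FR} gave this proposal a mathematical form. They studied which configurations on $\Z^d$ can be stabilized with finitely many topplings per site, and showed that the stationary measure $\mu$ lies on the border of this property. Their argument is conditional on the existence of infinite volume addition operators. Finiteness of avalanches on $\Z^2$ was proved only recently \cite{BR}. It is also known that the position of the transition depends on the initial measure \cite{FMR,FLW}.

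A conventional critical point comes with a diverging length, a diverging time, and power-law relaxation. For the sandpile these have been studied by simulation \cite{VDMZ}. Narayan and Middleton \cite{NM} related the model to the depinning of charge-density waves, and argued that in two dimensions its dynamics is governed by the dimension $5/4$ of the paths in a uniform spanning tree; see also \cite{FLDW}. Exact results are available in one dimension \cite{Da,KM} and on the complete graph \cite{Le}. For the divisible sandpile, which has continuous heights, the critical behavior is studied in \cite{LMPU,BP}.

In this paper we compute the exponents of the transition at $\mu$ in two dimensions. The main new result is the law $t^{8/13}$ for the number of topplings at the critical density, and the dynamical exponent $13/8$ that goes with it. We have not found these values in the literature. They arise as follows. In a square of side $L$, random fluctuations produce a surplus density of order $1/L$. To move this surplus out, each site must topple about $L$ times. A surplus density $\eps$ sustains topplings at rate $\eps^{5/8}$, in agreement with the picture of \cite{NM}. The square therefore relaxes in time $L\cdot L^{5/8}$.

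The proof compares the dynamics with steadily moving solutions, using the monotonicity known as Middleton's no-passing rule \cite{Mi}. We encode these solutions by spanning trees, through a variant of the burning bijection of Majumdar and Dhar \cite{MD}. Their mass is then a count of cycles. For the recurrent configurations themselves, this count goes back to \cite{Me,CL,LePe,KaW}. The main estimate shows that the mass fluctuates essentially no more than a sum of independent variables. The lower bound uses a change of measure in the spirit of Aizenman and Wehr \cite{AW}.

The result has limits. It holds in probability and up to subpolynomial factors. It is restricted to two dimensions. It does not cover Poisson initial heights, whose threshold appears to differ from the stationary density \cite{FLW}, and it does not give the law of a single avalanche.

The paper is arranged as follows. Section 2 fixes notation and section 3 states the main theorem. In section 4 we construct the moving solutions. Sections 5 and 6 estimate their mass and their shape, and section 7 proves the theorem. Section 8 treats other dynamics and other initial measures. The appendix derives the required estimates for the spanning tree from known results on loop-erased random walk.

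\section{Basic definitions}

A height configuration is a map $\eta:\Z^2\to\Z$. A site $x$ is unstable if $\eta(x)\ge4$, so the heights in \cite{FR} are ours plus one. Negative heights are allowed. The toppling matrix acts by
\[
\Delta f(x)=4f(x)-\sum_{y\sim x}f(y).
\]
We write $\Lambda_R=\{x:\|x\|_\infty\le R\}$, $\Lambda_\infty=\Z^2$ and $\partial_R=\{x:\|x\|_\infty=R\}$. The Euclidean norm is $|x|$.

In the \emph{parallel dynamics} in $\Lambda_R$, every unstable site of $\Lambda_R$ topples once in each time step. Let $u^R_t(x)$ be the number of topplings at $x$ in the first $t$ steps. Thus $u_0^R=0$, $u^R_t=0$ outside $\Lambda_R$, and $u^R_{t+1}=\Phi(u^R_t)$ on $\Lambda_R$, where
\[
\Phi(u)(x)=u(x)+\one\{\eta(x)-\Delta u(x)\ge4\}.
\]
We can rewrite this as
\begin{equation}\label{median}
\Phi(u)=\min\{u+1,\max\{u,\Psi(u)\}\},\qquad
\Psi(u)(x)=\Big\lfloor\tfrac14\Big(\eta(x)+\sum_{y\sim x}u(y)\Big)\Big\rfloor .
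\end{equation}
Hence $\Phi$ preserves the pointwise order, and $u^R_t$ is non-decreasing in $t$ and $R$. Moreover $u^R_t(0)\le t$ and $u^R_t(0)=u^{R\wedge t}_t(0)$. The limit $u^R_\infty$ counts the topplings needed to stabilize $\eta$ in $\Lambda_R$. The configuration is \emph{stabilizable} if $u^\infty_\infty$ is everywhere finite.

Let $V\subset\Z^2$ be finite. Two elements of $\Z^V$ are in the same \emph{class} if they differ on $V$ by $\Delta m$, for some integer function $m$ vanishing outside $V$. The number of classes equals the number of spanning trees of the wired graph, in which all sites outside $V$ are identified to one root. A configuration $\xi\in\{0,1,2,3\}^V$ is \emph{recurrent} if each non-empty $W\subset V$ contains a site $x$ with at most $\xi(x)$ neighbors in $W$. Each class contains exactly one recurrent configuration, and the stationary measure $\mu_V$ of the driven model is uniform on these \cite{Dhar}.

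As $V\uparrow\Z^2$ along any sequence, $\mu_V$ converges to a translation invariant measure $\mu$ \cite{AJ}. Its density is $\rho_c=17/8$ \cite{PPR,KW}.

\section{Main result}

Fix an integer $K\ge1$, and let $\nu$ be a probability measure on $\{-K,\dots,K\}$ with mean $\eps$. Our initial configuration is
\[
\eta=\xi+\zeta ,
\]
where $\xi$ has law $\mu$, and the $\zeta(x)$ have law $\nu$ and are independent of each other and of $\xi$. The density of $\eta$ is $\rho_c+\eps$. Put $\eps_\pm=\max(\pm\eps,0)$ and
\begin{equation}\label{U}
U=U(t,R,\eps)=\min\Big\{\,t^{8/13}+t\,\eps_+^{5/8},\quad R+\eps_+R^2,\quad 1/\eps_-\Big\},
\end{equation}
with the conventions $1/0=\infty$ and $0\cdot\infty=0$.

\begin{theorem}\label{main}
Let $\nu$ and $t,R\in\{1,2,\dots,\infty\}$ vary along a sequence in such a way that the variance of $\nu$ is at least $1/K$, and $U$ is finite and tends to infinity. Then
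\[
\frac{\log u^R_t(0)}{\log U}\longrightarrow1\qquad\text{in probability.}
\]
\end{theorem}

Some condition on the variance is necessary, because nothing topples when $\zeta=0$. The critical exponents can be read off from \eqref{U}.
\begin{enumerate}
\item \emph{Relaxation at criticality.} For $\eps=0$ and $R=\infty$, the origin topples $t^{8/13+o(1)}$ times. Its average toppling rate decays with exponent $\theta=5/13$.
\item \emph{Finite size.} For $\eps=0$, the growth saturates at the value $R$, at time $R^z$ with $z=13/8$.
\item \emph{Below the critical density.} For $\eps\uparrow0$, the growth saturates at the value $1/|\eps|$. To reach it one needs a box of side $|\eps|^{-\nu_\perp}$ and a time $|\eps|^{-\nu_\parallel}$, with $\nu_\perp=1$ and $\nu_\parallel=13/8$.
\item \emph{Above the critical density.} For $\eps\downarrow0$, $R=\infty$ and $t=\lceil\eps^{-p}\rceil$ with $p>13/8$, the average toppling rate is $\eps^{\beta+o(1)}$ with $\beta=5/8$.
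\end{enumerate}

Throughout, $\delta\in(0,1/10)$ is arbitrary. Positive constants $c,C$ depend only on $K$, and $c_\delta,C_\delta$ depend only on $K$ and $\delta$. The condition on the variance is used only at the very end of section 7.

\section{Moving profiles and spanning trees}

Fix $a\in(0,1/4)$. Give each edge $e=xy$ a \emph{delay} $a_e=a_{xy}$, uniform on $[a,2a]$, independently of each other and of $\eta$. Let $V$ be a finite square and $\partial V$ its outer boundary. For $\phi:V\cup\partial V\to\R$ and $y\sim x\in V$ we write
\[
\psi_{xy}=\phi(y)-\phi(x)-a_{xy}.
\]

\begin{definition}
The function $\phi$ is a \emph{profile} for $\eta$ in $V$ if, for every $x\in V$, at least one $\psi_{xy}$ is an integer and
\begin{equation}\label{profile}
\eta(x)=-\sum_{y\sim x}\lfloor\psi_{xy}\rfloor .
\end{equation}
\end{definition}

Adding a constant, or a linear function with integer coefficients, to a profile gives another profile for the same $\eta$. The next lemma shows that a profile behaves like a solution moving at a speed between $a$ and $2a$.

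\begin{lemma}\label{compare}
Let $\phi$ be a profile for $\eta$ in $V\supset\Lambda_{R+1}$.
\begin{itemize}
\item[a)] For all finite $t$, $\ u^R_t(0)\le2at+\phi(0)-\min_{\Lambda_{R+1}}\phi$.
\item[b)] Let $H=\max_{\Lambda_R}\phi$ and $H'=\max_{\partial_R}\phi$. If $t\ge\lceil(H-H')/a\rceil$, then $u^R_t(0)\ge\phi(0)-H'-1$.
\end{itemize}
\end{lemma}

\begin{proof}
For real $r$ put $v_r=\lfloor\phi+r\rfloor$. Let $x\in V$ and $k=v_r(x)$. Since $\phi(x)+r\in[k,k+1)$,
\[
k+\lfloor\psi_{xy}\rfloor\le v_{r-a_{xy}}(y)\le k+\lceil\psi_{xy}\rceil .
\]
One of the $\psi_{xy}$ is an integer, so \eqref{profile} gives
\[
4k\le\eta(x)+\sum_{y\sim x}v_{r-a_{xy}}(y)\le4k+3 .
\]
Therefore $\Psi(v_{r-2a})\le v_r\le\Psi(v_{r-a})$ on $V$. By \eqref{median},
\begin{equation}\label{subsuper}
\Phi(v_{r-2a})\le v_r\le\Phi(v_{r-a})\quad\text{on }V.
\end{equation}

For a), take $r=-\min_{\Lambda_{R+1}}\phi$. Then $v_r\ge0$ on $\Lambda_{R+1}$. Induction with \eqref{subsuper} gives $u^R_s\le v_{r+2as}$ on $\Lambda_{R+1}$ for all $s$.

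For b), put $s_0=\lceil(H-H')/a\rceil$. We have $v_{-H}\le0$ on $\Lambda_R$, and $v_{as-H}\le0$ on $\partial_R$ for all $s\le s_0$. Induction gives $u^R_s\ge v_{as-H}$ on $\Lambda_R$ for $s\le s_0$. Evaluate this at the origin with $s=s_0$.
\end{proof}

Now fix boundary values $b:\partial V\to\R$. A spanning tree $T$ of the wired graph gives each $x\in V$ a parent, and a path to some site $z(x)\in\partial V$. Let $D(x)$ be the sum of the delays along this path. Define $\phi_T=b$ on $\partial V$ and
\[
\phi_T(x)=b(z(x))-D(x),\qquad x\in V.
\]
For this function, $\psi_{xy}=0$ when $y$ is the parent of $x$. Almost surely no other $\psi_{xy}$ is an integer. Define $\eta_T$ by \eqref{profile}. For every integer function $m$ vanishing outside $V$, the function $\phi_T+m$ is then a profile for $\eta_T+\Delta m$.

\begin{lemma}\label{bijection}
Almost surely, the map sending $T$ to the class of $\eta_T$ is a bijection. In particular, every $\eta\in\Z^V$ has a profile $\phi_T+m$ with boundary values $b$. If the class of $\eta$ is uniform, then $T$ is a uniform spanning tree, independent of the delays.
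\end{lemma}

\begin{proof}
There are as many trees as classes, so it suffices to prove injectivity. Suppose $\eta_T=\eta_{T'}+\Delta m$. Then $\phi=\phi_T$ and $\phi'=\phi_{T'}+m$ are profiles for the same configuration, and they agree on $\partial V$.

Suppose $\phi-\phi'$ has a positive maximum at $x$. Then $\psi_{xy}\le\psi'_{xy}$ for all $y\sim x$, and \eqref{profile} forces $\lfloor\psi_{xy}\rfloor=\lfloor\psi'_{xy}\rfloor$. Let $y$ be the parent of $x$ in $T'$. Then $\psi'_{xy}$ is an integer, so $\psi_{xy}=\psi'_{xy}$, and the maximum is also attained at $y$. Repeating this step we reach $\partial V$, a contradiction. The same argument with $T$ excludes a negative minimum. So $\phi=\phi'$. The parent of $x$ is the only neighbor $y$ with $\psi_{xy}\in\Z$, and hence $T=T'$.
\end{proof}

The shape of a profile is determined by the equation $\Delta\phi=\eta-h$, where by \eqref{profile}
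\[
h(x)=\sum_{y\sim x}f_{xy},\qquad f_{xy}=\psi_{xy}-\lfloor\psi_{xy}\rfloor+a_{xy}\in[0,3/2].
\]
For an edge $e=xy$ inside $V$ we have $f_{xy}+f_{yx}=1+N_e$. Here $N_e=0$ if $e\in T$. If $e\notin T$, then $N_e\in\{0,1\}$ is the number of integers within distance $a_e$ of $\phi(y)-\phi(x)$.

For a function $F$ on edges write $\bar F(x)=\frac12\sum_{e\ni x}F_e$. For an antisymmetric function $J$ on directed edges write $\dv J(x)=\sum_{y\sim x}J_{xy}$. With $J_{xy}=(f_{xy}-f_{yx})/2$, we obtain at all sites not adjacent to $\partial V$
\begin{equation}\label{hdec}
h=2+\bar N+\dv J,\qquad|J|\le1 .
\end{equation}

Let $\Gamma_e$ be the cycle that an edge $e=xy\notin T$ forms with $T$. If this cycle avoids the root, then $\phi(y)-\phi(x)\equiv D(x)-D(y)$ modulo $1$. In that case $N_e=A_e+B_e$, where
\begin{equation}\label{AB}
\begin{split}
A_e&=\one\{|D(x)-D(y)|<a_e\},\\
B_e&=\one\{|D(x)-D(y)-k|<a_e\text{ for some integer }k\ne0\}.
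\end{split}
\end{equation}
For $e\in T$ we put $A_e=B_e=0$. The variables $A_e$ alone describe the recurrent configurations.

\begin{lemma}\label{recurrent}
Let $\xi_T(x)=\#\{y\sim x:D(y)+a_{xy}>D(x)\}$, with $D=0$ on $\partial V$. If $T$ is uniform, then $\xi_T$ has law $\mu_V$. At sites not adjacent to $\partial V$,
\begin{equation}\label{xidec}
\xi_T=2+\bar A+\dv J',\qquad|J'|\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Multiplying all delays by a constant does not change $\xi_T$. If $b=0$ and the delays are small enough, then $\xi_T=\eta_T$. So $T\mapsto\xi_T$ is injective by Lemma \ref{bijection}.

The parent of $x$ is not counted in $\xi_T(x)$, so $\xi_T\le3$. In any non-empty $W\subset V$, a site $x$ that minimizes $D$ has at most $\xi_T(x)$ neighbors in $W$. Thus $\xi_T$ is recurrent, and the map is a bijection onto the recurrent configurations. Finally, an edge $e$ contributes a total of $1+A_e$ to the heights at its two ends. This gives \eqref{xidec}.
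\end{proof}

\section{Counting cycles}

As $V\uparrow\Z^2$, the uniform spanning tree of the wired graph converges locally to a random tree $\T$. This tree has one end, and its law is invariant under the symmetries of the lattice \cite{LP}.

For $e=xy\notin\T$, the paths from $x$ and $y$ to infinity merge at a vertex that we call the \emph{base} of the cycle $\Gamma_e$. The two paths up to the base are the \emph{arms}. We define $A_e$ and $B_e$ by \eqref{AB}, reading $D(x)-D(y)$ as the difference between the total delays of the two arms. Because $\T$ has one end, the base is almost surely determined by a finite part of $\T$. So these stationary fields are the local limits of the finite volume ones. Events and expectations that involve $\Gamma_e$ are always restricted to $\{e\notin\T\}$.

The following estimates are proved in the appendix.

\begin{lemma}\label{tails}
As $r\to\infty$,
\begin{itemize}
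\item[a)] $\Pp(\diam\Gamma_e>r)\le r^{-3/4+o(1)}$,
\item[b)] $\Pp(|\Gamma_e|\ge r)=r^{-3/5+o(1)}$,
\item[c)] $\E\big[\,|\Gamma_e|^{-1};\ \diam\Gamma_e>r\big]\le r^{-2+o(1)}$.
\end{itemize}
\end{lemma}

For a cycle $\Gamma$ of $\Z^2$, let $a(\Gamma)$ be its total delay and put
\[
A(\Gamma)=\sum_{e\in\Gamma}A_e\one\{\Gamma_e=\Gamma\},\qquad
B(\Gamma)=\sum_{e\in\Gamma}B_e\one\{\Gamma_e=\Gamma\}.
\]
Both variables take values in $\{0,1\}$.

\begin{lemma}\label{cycles}
The probability $\pi(\Gamma)=\Pp(\Gamma_e=\Gamma)$ is the same for all $e\in\Gamma$. Moreover:
\begin{itemize}
\item[a)] $\E A(\Gamma)=\pi(\Gamma)$ and $\E B(\Gamma)=2\pi(\Gamma)\,\E\lfloor a(\Gamma)\rfloor$.
\item[b)] If $\Gamma$ and $\Gamma'$ share no edge, then $\Cov(A(\Gamma),A(\Gamma'))\le0$ and $\Cov(B(\Gamma),B(\Gamma'))\le0$.
\item[c)] $\sum_{\Gamma'}\E[A(\Gamma)A(\Gamma')]\le2|\Gamma|\pi(\Gamma)$, where the sum is over all $\Gamma'\ne\Gamma$ that share an edge with $\Gamma$.
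\end{itemize}
\end{lemma}

\begin{proof}
It suffices to work in a large wired square. Let $\tau$ be its number of spanning trees. The map $T\mapsto H=T+e$ is a bijection from trees with $\Gamma_e=\Gamma$ to connected spanning subgraphs $H$ whose only cycle is $\Gamma$. So $\pi(\Gamma)$ does not depend on $e$, and there are $\tau\pi(\Gamma)$ such subgraphs.

a) Fix $H$ and the delays. The base is the vertex of $\Gamma$ nearest to the root in $H$, whichever edge of $\Gamma$ is removed. List the edges of $\Gamma$ in order as $e_1,e_2,\dots$, starting at the base, and let $S_i=a_{e_1}+\dots+a_{e_i}$. In the tree $H-e_i$, the edge $e_i=xy$ has, up to sign,
\[
D(x)-D(y)=S_{i-1}+S_i-a(\Gamma).
\]
The interval of radius $a_{e_i}$ around this number is $(2S_{i-1}-a(\Gamma),\,2S_i-a(\Gamma))$. As $i$ varies, these intervals tile $(-a(\Gamma),a(\Gamma))$, and almost surely no endpoint is an integer. Hence
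\begin{equation}\label{tile}
\sum_{e\in\Gamma}A_e(H-e)=1,\qquad\sum_{e\in\Gamma}B_e(H-e)=2\lfloor a(\Gamma)\rfloor .
\end{equation}
Now sum over $H$.

b) A triple $(T,e,e')$ with $\Gamma_e=\Gamma$ and $\Gamma_{e'}=\Gamma'$ is the same thing as a connected spanning subgraph $H$ whose only cycles are $\Gamma$ and $\Gamma'$, together with arbitrary edges $e\in\Gamma$ and $e'\in\Gamma'$. Both bases are determined by $H$. So the sum over $(e,e')$ is a product of two sums of the form \eqref{tile}. The number of such $H$ is
\[
\tau\,\Pp(\Gamma-e\subset T,\ \Gamma'-e'\subset T)\le\tau\pi(\Gamma)\pi(\Gamma'),
\]
by negative correlation in the uniform spanning tree \cite[Section 4.2]{LP}. Since $a(\Gamma)$ and $a(\Gamma')$ are independent, both claims follow.

c) Suppose $\Gamma_e=\Gamma$, $\Gamma_{e'}=\Gamma'$ and $A_e=A_{e'}=1$. Put $H=T+e+e'$. On every edge $xy$ of $H$ we have $|D(x)-D(y)|\le a_{xy}$, with equality exactly on $T$. So $D$ is the distance to the root in $H$, with the delays as edge lengths. Thus $H$ determines $T$, and with it $e$, $e'$ and $\Gamma'$.

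The cycle $\Gamma'$ contains an edge $e''\notin\Gamma$ with an endpoint on $\Gamma$. The graph $H-e''$ is connected, and its only cycle is $\Gamma$. There are at most $2|\Gamma|$ choices for $e''$, and $\tau\pi(\Gamma)$ choices for $H-e''$.
\end{proof}

By a) and translation invariance, every function $F\ge0$ of cycles that is invariant under the lattice symmetries satisfies
\begin{equation}\label{transport}
\E[A_eF(\Gamma_e)]=\E\frac{F(\Gamma_e)}{|\Gamma_e|},\qquad
\E[B_eF(\Gamma_e)]=\E\frac{2\lfloor a(\Gamma_e)\rfloor F(\Gamma_e)}{|\Gamma_e|}.
\end{equation}
Averaging \eqref{xidec} over $V$ gives $\rho_c=2+\E\bar A(0)$. By \eqref{hdec}, a moving profile requires the additional density
\[
\kappa=\kappa(a)=\E\bar B(0).
\]
By \eqref{transport}, $\kappa$ lies between $2a\,\Pp(|\Gamma_e|\ge1/a)$ and $8a\,\Pp(|\Gamma_e|\ge1/(2a))$. Lemma \ref{tails}b therefore gives
\begin{equation}\label{kappa}
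c_\delta\,a^{\delta}q\le\kappa\le C_\delta\,a^{-\delta}q,\qquad\text{where } q=a^{8/5}.
\end{equation}

We now estimate local averages of $\bar A$ and $\bar B$. Let $P=I-\Delta/8$ be the transition operator of the lazy random walk, and let $p_j$ be the kernel of $P^j$. We use the standard Gaussian bounds \cite{HS}
\begin{equation}\label{gauss}
p_j(x)+\sqrt{j+1}\,|\nabla p_j(x)|\le G_j(x),\qquad G_j(x)=\frac{C}{j+1}\,e^{-c|x|^2/(j+1)} .
\end{equation}
For $r>0$ write $\bar B=\bar B_{\le r}+\bar B_{>r}$, according to whether $\diam\Gamma_e\le r$ or not. For a stationary field, $\|\cdot\|_p$ denotes the $L^p$ norm of its value at the origin.

\begin{lemma}\label{smooth}
For all $j\ge0$ and $r>0$,
\begin{gather}
\|P^j(\bar A-\E\bar A)\|_{3/2}\le\frac{C}{\sqrt{j+1}},\qquad
\|P^j(\bar A-\E\bar A)\|_2\le\frac{C_\delta(j+1)^\delta}{\sqrt{j+1}},\label{smoothA}\\
\|P^j(\bar B_{\le r}-\E\bar B_{\le r})\|_2\le\frac{Cr\sqrt\kappa}{\sqrt{j+1}},\qquad
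\E\bar B_{>r}\le C_\delta\,a\,r^{-3/4+\delta}.\label{smoothB}
\end{gather}
\end{lemma}

\begin{proof}
Put $s=\sqrt{j+1}$. Let $F^+(\Gamma)$ and $F^-(\Gamma)$ be the maximum and minimum of $p_j$ on $\Gamma$. After adjusting the constants in $G_j$, \eqref{gauss} gives
\begin{equation}\label{Fpm}
F^+(\Gamma)\le G_j(x),\qquad F^+(\Gamma)-F^-(\Gamma)\le G_j(x)\diam(\Gamma)/s,
\end{equation}
whenever $x\in\Gamma$ and $\diam\Gamma\le s$. Note that $\sum_xG_j(x)\le C$ and $G_j\le C/s^2$.

Write $P^j\bar A(0)=Y+Y'$, where $Y$ comes from the cycles of diameter at most $s$. Then $Y^-\le Y\le Y^+$, where
\[
Y^\pm=\sum_{\diam\Gamma\le s}F^\pm(\Gamma)A(\Gamma).
\]
We bound the variance by Lemma \ref{cycles}b and c, using $2F(\Gamma)F(\Gamma')\le F(\Gamma)^2+F(\Gamma')^2$ for overlapping cycles:
\[
\Var Y^\pm\le3\sum_{\diam\Gamma\le s}F^\pm(\Gamma)^2|\Gamma|\pi(\Gamma)
=3\sum_e\E[F^\pm(\Gamma_e)^2;\ \diam\Gamma_e\le s]\le\frac C{s^2}.
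\]
By \eqref{transport}, $\E[A_e\diam\Gamma_e]\le1$. So \eqref{Fpm} gives $\E(Y^+-Y^-)\le C/s$. Together, these bounds give $\|Y-\E Y\|_2\le C/s$.

The remainder satisfies $0\le Y'\le2$. By \eqref{transport} and Lemma \ref{tails}c, $\E Y'\le C_\delta s^{-2+\delta}$. Hence $\|Y'\|_p\le C_\delta s^{(-2+\delta)/p}$. Taking $p=3/2$ and $p=2$ proves \eqref{smoothA}.

The second bound in \eqref{smoothB} follows from \eqref{transport} and Lemma \ref{tails}a. The first bound is trivial for $r<1$. It is also immediate for $r>s$, because $\|\bar B\|_2^2\le2\kappa$.

For $1\le r\le s$, the variable $P^j\bar B_{\le r}(0)$ lies between the two sums
\[
W^\pm=\sum_{\diam\Gamma\le r}F^\pm(\Gamma)B(\Gamma).
\]
By \eqref{Fpm}, $\E W^+\le C\kappa$ and $\E(W^+-W^-)\le C\kappa r/s$. In a given tree, at most $Cr^2$ cycles $\Gamma_{e'}$ of diameter at most $r$ meet a given cycle of diameter at most $r$. Lemma \ref{cycles}b therefore gives
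\[
\Var W^\pm\le Cr^2s^{-2}\,\E W^+\le C\kappa r^2/s^2 .
\]
Since $\kappa\le2$, this completes the proof.
\end{proof}

\section{The shape of a profile}

Let $V_n=\{1,\dots,n\}^2$. Put $\eta_n=\xi_n+\zeta$ on $V_n$, where $\xi_n$ has law $\mu_{V_n}$ and is independent of $\zeta$. The class of $\eta_n$ is uniform. Let $\phi$ be the profile given by Lemma \ref{bijection} for the boundary values $b(y)=(\kappa-\eps)|y|^2/4$, and write
\[
\phi(y)=(\kappa-\eps)|y|^2/4+w(y).
\]
Then $w=0$ on $\partial V_n$, and $\Delta w=g$ in $V_n$, where $g=\eta_n-h+\kappa-\eps$. Note that $|g|\le C$. By \eqref{hdec} and \eqref{xidec}, away from the boundary,
\begin{equation}\label{gdec}
g=(\zeta-\eps)+(\bar A'-\E\bar A)-(\bar N-\E\bar A-\kappa)+\dv(J'-J).
\end{equation}
Here $A'$ belongs to the uniform tree that represents $\xi_n$, and $N$ belongs to the uniform tree that represents $\phi$. The expectations refer to the stationary fields. The two trees are dependent. This will not matter, because we estimate the terms of \eqref{gdec} separately.

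Extend $w$ and $g$ by odd reflection to the torus of side $2(n+1)$. The equation $\Delta w=g$ then holds everywhere. Let $X$ be an independent uniform point of $V_n$. For finite $S\subset\Z^2$ put
\[
Z(S)=\min_{\ell\text{ affine}}\ \max_{y\in S}|w(X+y)-\ell(y)| .
\]

\begin{proposition}\label{shape}
Let $s\ge2$ be an integer and let $\Err(s)=(s/a)^\delta(qs)^{4/7}$. Then
\begin{align}
\limsup_{n\to\infty}\E Z(\Lambda_s)&\le C_\delta\,s\,\big(s^\delta+\Err(s)\big),\label{Zbox}\\
\limsup_{n\to\infty}\E Z(\partial_s\cup\{0\})&\le C_\delta\,s\,\big(1+\Err(s)\big).\label{Zring}
\end{align}
\end{proposition}

\begin{proof}
Since $\delta$ is arbitrary, we may replace it by a fixed multiple of itself, and we may absorb factors $\log s$ into $\Err(s)$. The choice $r=(a^{1/5}s)^{4/7}$ in \eqref{smoothB}, together with \eqref{kappa} and $q^{4/7}=a^{32/35}$, gives
\begin{equation}\label{choice}
r\sqrt\kappa+s\,\E\bar B_{>r}\le C_\delta\,\Err(s).
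\end{equation}
This holds for all real $s\ge1$.

We need a maximal inequality. For a stationary field $F$, Jensen's inequality gives
\begin{equation}\label{maximal}
\Big\|\max_{y\in S}|P^jF(y)|\Big\|_p\le n_j(S)^{1/p}\,\|P^{\lfloor j/2\rfloor}F\|_p,\qquad
n_j(S)=\sum_z\max_{y\in S}p_{\lceil j/2\rceil}(z-y).
\end{equation}
For $j\le s^2$, \eqref{gauss} shows that
\[
n_j(\Lambda_s)\le\frac{Cs^2}{j+1},\qquad n_j(\partial_s\cup\{0\})\le\frac{Cs}{\sqrt{j+1}}.
\]
Now decompose
\begin{equation}\label{split}
w=\frac18\sum_{j<s^2}P^jg+P^{s^2}w .
\end{equation}

\emph{Small scales.} On $X+\Lambda_s$, the sum in \eqref{split} depends on $g$ only in a window of fixed size around $X$. As $n\to\infty$, the bounded fields $\bar A'$ and $\bar N$ in this window converge in law to the stationary fields $\bar A$ and $\bar A+\bar B$, respectively. We bound the expected maximum of the sum term by term.

The divergence term satisfies $|P^j\dv(J'-J)|\le C/\sqrt{j+1}$, by summation by parts and \eqref{gauss}. It contributes at most $Cs$.

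For $\bar A-\E\bar A$ on $\Lambda_s$, use \eqref{maximal} with $p=2$ and \eqref{smoothA}. The contribution is at most
\[
C_\delta\sum_{j<s^2}s\,(j+1)^{-1+\delta}\le C_\delta s^{1+2\delta}.
\]
On $\partial_s\cup\{0\}$ use $p=3/2$ instead. The contribution is then at most
\[
C\sum_{j<s^2}s^{2/3}(j+1)^{-5/6}\le Cs .
\]
The same bounds hold for $\zeta-\eps$, since $\|P^j(\zeta-\eps)\|_2\le C/\sqrt{j+1}$.

For $\bar B-\kappa$, use $p=2$ for the part $\bar B_{\le r}$ and $p=1$ for the part $\bar B_{>r}$. By \eqref{smoothB} and \eqref{choice}, the contribution on $\Lambda_s$ is at most
\[
C\sum_{j<s^2}\frac{s\,r\sqrt\kappa+s^2\,\E\bar B_{>r}}{j+1}\le C_\delta\,s\,\Err(s)\log s .
\]

\emph{Large scales.} In this step the norms include an average over the torus. A uniform shift makes any field on the torus stationary, so \eqref{maximal} still applies. The law of $X$ is at most $16$ times the uniform law on the torus.

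Let $\nabla^2$ denote any second difference. By Taylor's formula and \eqref{maximal} with $p=1$, the contribution of $P^{s^2}w$ to $\E Z(\Lambda_s)$ is at most
\begin{equation}\label{hessian}
Cs^2\max_{\nabla^2}\|\nabla^2P^{m}w\|_1,\qquad m=\lfloor s^2/2\rfloor .
\end{equation}
By \eqref{gauss}, the kernel of $\nabla^2P^j$ has $\ell^1$ norm at most $C/(j+1)$. By Parseval's identity, $\|\nabla^2v\|_2\le\|\Delta v\|_2$ for every function $v$ on the torus. Hence, for any $M>m$,
\begin{equation}\label{top}
\|\nabla^2P^mw\|_1\le C\sum_{j=m}^{M-1}\frac{\|P^{\lfloor j/2\rfloor}g\|_1}{j}+\|P^Mg\|_2 .
\end{equation}
For fixed $j\ge1$, \eqref{gdec}, Lemma \ref{smooth} and \eqref{choice} give
\[
\limsup_{n\to\infty}\|P^jg\|_1\le C_\delta\,\frac{1+\Err(\sqrt j)}{\sqrt j}.
\]
The right hand side is a sum of two negative powers of $j$. Since $g$ is bounded, the last term of \eqref{top} vanishes if we let first $n\to\infty$ and then $M\to\infty$. The sum in \eqref{top} is, in this limit, at most $C_\delta(1+\Err(s))/s$. So \eqref{hessian} contributes at most $C_\delta s(1+\Err(s))$.
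\end{proof}

\section{Proof of the main theorem}

Move the origin to $X$, and subtract from $\phi$ a constant and a linear function with integer coefficients. For any affine function $\ell$, this produces a profile for $\eta_n(X+\cdot)$ of the form
\begin{equation}\label{local}
\tilde\phi(y)=(\kappa-\eps)\frac{|y|^2}4+\big(w(X+y)-\ell(y)\big)+v\cdot y,\qquad\|v\|_\infty\le\frac12 .
\end{equation}
As $n\to\infty$, the distance from $X$ to $\partial V_n$ tends to infinity in probability, and $\eta_n(X+\cdot)$ converges locally in law to $\eta$. For finite $t$, the variable $u^R_t(0)$ is a bounded local function of the configuration. So bounds obtained from \eqref{local} and Lemma \ref{compare} pass to $\eta$ in the limit.

\begin{proposition}\label{upper}
\begin{itemize}
\item[a)] For finite $R$, $\ \E u^R_\infty(0)\le\eps_+(R+1)^2/2+C_\delta R^{1+\delta}$.
\item[b)] Suppose $\alpha=\kappa(a)-\eps>0$. For all $R$, all finite $t$ and all integers $L\ge2$,
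\[
\Pp\Big(u^R_t(0)>2at+2\alpha L^2+\frac2\alpha\Big)\le C_\delta\,\frac{L^\delta+\Err(L)}{\alpha L}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
a) Choose $\ell$ optimal for $\Lambda_{R+1}$. Lemma \ref{compare}a gives
\[
u^R_t(0)\le2at+\eps_+(R+1)^2/2+2Z(\Lambda_{R+1})+R+1 .
\]
Take expectations and use \eqref{Zbox}. Then let $a\to0$, and finally $t\to\infty$.

b) We may assume $R\le t$. Put $s_i=2^iL$, for $i$ from $0$ up to the first index with $s_i>R$. By \eqref{Zbox} and Markov's inequality, in the limit $n\to\infty$ the event
\[
Z(\Lambda_{s_i})\le\alpha s_i^2/192\quad\text{for all }i
\]
fails with at most the stated probability. Suppose it holds, and let $\ell_i$ be optimal for $\Lambda_{s_i}$.

The affine function $\ell_{i+1}-\ell_i$ is bounded by $5\alpha s_i^2/192$ on $\Lambda_{s_i}$. It is therefore bounded by $5\alpha s_is_k/192$ on $\Lambda_{s_k}$, for $k>i$. Summing over $i<k$ shows that $|w(X+\cdot)-\ell_0|\le\alpha s_k^2/32$ on $\Lambda_{s_k}$. Hence
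\[
|w(X+y)-\ell_0(y)|\le\alpha|y|^2/8+\alpha L^2,\qquad y\in\Lambda_{R+1}.
\]
With $\ell=\ell_0$ in \eqref{local}, we obtain on $\Lambda_{R+1}$
\[
\tilde\phi(y)-\tilde\phi(0)\ge\alpha|y|^2/8-|y|-2\alpha L^2\ge-2/\alpha-2\alpha L^2 .
\]
Now apply Lemma \ref{compare}a.
\end{proof}

\begin{proposition}\label{lower}
Let $L\ge2$ be an integer. Suppose that $\eps L\ge64$, $\kappa(a)\le\eps/2$ and $t\ge6\eps L^{2+\delta}/a$. Then
\[
\Pp\Big(u^L_t(0)<\frac{\eps L^2}{16}\Big)\le C_\delta\,\frac{1+\Err(L)}{\eps L}.
\]
\end{proposition}

\begin{proof}
We may assume that $t$ is finite. Put $Z_1=Z(\partial_L\cup\{0\})$ and $Z_2=Z(\Lambda_L)$. By Proposition \ref{shape}, in the limit $n\to\infty$ the event
\[
Z_1\le\eps L^2/64,\qquad Z_2\le\eps L^{2+\delta}
\]
fails with at most the stated probability. Suppose it holds.

Let $\ell$ be optimal for $\partial_L\cup\{0\}$. It differs from an optimal function for $\Lambda_L$ by at most $Z_1+Z_2$ on $\partial_L$, and hence on all of $\Lambda_L$. So $|w(X+\cdot)-\ell|\le Z_1+2Z_2$ on $\Lambda_L$. For the profile \eqref{local}, the quantities in Lemma \ref{compare}b satisfy
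\begin{align*}
\tilde\phi(0)-H'-1&\ge\eps L^2/8-2Z_1-L-1\ge\eps L^2/16,\\
H-H'&\le\eps L^2/2+2Z_1+4Z_2+2L\le5\eps L^{2+\delta}.
\end{align*}
The claim follows from that lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small $\gamma>0$, and then a $\delta$ much smaller than $\gamma$. We show that
\[
U^{1-3\gamma}\le u^R_t(0)\le U^{1+3\gamma}
\]
with probability tending to one. By passing to subsequences, we may treat the cases below separately. All inequalities are meant for large $U$.

\medskip
\emph{Upper bound.} If $U=R+\eps_+R^2$, use Proposition \ref{upper}a and Markov's inequality.

If $U=1/\eps_-$, use Proposition \ref{upper}b with $L=\lceil U^{1+\gamma}\rceil$, and let $a\to0$ for fixed finite $t$. This gives
\[
\Pp\big(u^R_t(0)>3L^2/U+3U\big)\le C_\delta UL^{\delta-1}.
\]
The right hand side tends to zero. It does not depend on $t$, so the bound also holds for $t=\infty$.

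If $U=t^{8/13}+t\eps_+^{5/8}$, put $a=U^{1+\gamma}/t$. When $a\ge1/4$, the bound $u^R_t(0)\le t$ suffices. Otherwise we have $q\ge1/U$ and $q\ge U^{8\gamma/5}\eps_+$. By \eqref{kappa}, $\kappa\ge c_\delta qU^{-\delta}\ge2\eps_+$, so that $\alpha=\kappa-\eps\ge\kappa/2$. Take $L=\lceil U^\gamma/\alpha\rceil$. Then
\[
2at+2\alpha L^2+2/\alpha\le U^{1+3\gamma},\qquad qL\le C_\delta U^{\gamma+\delta}.
\]
The probability in Proposition \ref{upper}b is at most $U^{-3\gamma/7+O(\delta)}$, which tends to zero.

\medskip
\emph{Lower bound when $\eps\ge U^{\gamma-1}$.} Choose $L$ and $a$ by
\[
L=\big\lceil(U^{1-\gamma/2}/\eps)^{1/2}\big\rceil,\qquad q=\eps U^{-\gamma/4}.
\]
Then $\eps L\ge U^{\gamma/4}$, and $\kappa\le\eps/2$ by \eqref{kappa}. Since $L+\eps L^2=o(U)$, \eqref{U} gives $L\le R$. Since $\eps U\ge1$, \eqref{U} also gives $t\ge U\eps^{-5/8}/4$, and this exceeds $6\eps L^{2+\delta}/a$. By Proposition \ref{lower}, $u^R_t(0)\ge U^{1-\gamma/2}/16$ outside an event of probability at most $U^{O(\delta)}(\eps L)^{-3/7}$. This probability tends to zero.

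\medskip
\emph{Lower bound when $\eps<U^{\gamma-1}$.} In this case \eqref{U} implies
\[
|\eps|\le U^{\gamma-1},\qquad R\ge U^{1-\gamma}/2,\qquad t\ge U^{13(1-\gamma)/8}.
\]
Let $\mathcal L$ be the set of powers of two in $[U^{1-3\gamma},U^{1-2\gamma}]$. Then $|\mathcal L|\to\infty$. Fix $Q\ge64$, and let $\sigma^2\ge1/K$ be the variance of $\nu$. For $L\in\mathcal L$ define
\[
\nu_L(k)=\nu(k)\big(1+\lambda_L(k-\eps)\big),\qquad\lambda_L=(Q/L-\eps)/\sigma^2 .
\]
Since $|\eps|L\le1$, we have $|\lambda_L|\le K(Q+1)/L$. So $\nu_L$ is a probability measure on $\{-K,\dots,K\}$, and its mean is $Q/L$.

Apply Proposition \ref{lower} to $\nu_L$, with $a$ determined by $q=L^{-1-\gamma}$. Then $\kappa\le Q/(2L)$, $\Err(L)\le1$, and
\[
6QL^{1+\delta}/a\le L^{13(1+\gamma)/8}\le t .
\]
The variable $u^L_t(0)$ depends only on the heights in $\Lambda_L$. In terms of the original measure, the proposition therefore gives
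\begin{equation}\label{tilt}
\E\big[W_L\one\{u^L_t(0)<L\}\big]\le\frac{C_\delta}Q,\qquad
W_L=\prod_{x\in\Lambda_L}\big(1+\lambda_L(\zeta(x)-\eps)\big).
\end{equation}
We have $\E W_L=1$. For $L\le L'$,
\[
\E[W_LW_{L'}]=(1+\lambda_L\lambda_{L'}\sigma^2)^{|\Lambda_L|}\le\exp\big(9K(Q+1)^2L/L'\big).
\]
For fixed $Q$, the average $\overline W$ of the $W_L$ over $L\in\mathcal L$ therefore has variance $O(1/|\mathcal L|)$.

The event $\{u^R_t(0)<U^{1-3\gamma}\}$ is contained in each of the events in \eqref{tilt}. Averaging over $L$ gives
\[
\Pp\big(u^R_t(0)<U^{1-3\gamma}\big)\le\frac{C_\delta}Q+\E|\overline W-1|=\frac{C_\delta}Q+o(1).
\]
Since $Q$ is arbitrary, this completes the proof.
\end{proof}

\section{Other dynamics and other initial measures}

\subsection{Random sequential toppling}

Attach independent Poisson clocks of rate one to the sites of $\Lambda_R$. When a clock rings, its site topples once if it is unstable. This is the Markov process considered in \cite{FR}. Let $\tilde u^R_t(x)$ be the number of topplings at $x$ up to time $t$.

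\begin{theorem}
Theorem \ref{main} holds with $\tilde u^R_t$ in place of $u^R_t$.
\end{theorem}

\begin{proof}
Multiplying $t$ by a constant changes $U$ by a bounded factor. So it suffices to find $c>0$ such that
\begin{equation}\label{async}
u^R_{\lfloor ct\rfloor}(0)\le\tilde u^R_t(0)\le u^R_{\lceil t/c\rceil}(0)
\end{equation}
with probability tending to one as $t\to\infty$, uniformly in $R$ and $\eta$.

A \emph{chain} is a sequence of rings at increasing times whose consecutive sites are equal or adjacent. Suppose the longest chain ending with a given ring at $x$ has length $k$. By induction on $k$ and monotonicity of $\Phi$, we have $\tilde u^R(x)\le u^R_k(x)$ just after this ring. The expected number of chains of length $k$ that end at the origin before time $t$ is at most $(5t)^k/k!$. This gives the upper bound in \eqref{async}.

For the lower bound, let $t_0(x)=0$. Let $t_k(x)$ be the first ring at $x$ after all the times $t_{k-1}(y)$, where $y\in\Lambda_R$ is equal or adjacent to $x$. By monotonicity, $\tilde u^R_{t_k(x)}(x)\ge u^R_k(x)$. The time $t_k(0)$ is a maximum, over at most $5^k$ sequences of sites, of the time needed to see successive rings along the sequence. Each of these times is a sum of $k$ independent exponential variables. Hence $\Pp(t_k(0)>t)\le10^ke^{-t/2}$, which tends to zero for $k=\lfloor ct\rfloor$ and small $c$.
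\end{proof}

\subsection{Product measures}

Call a law $p$ on $\Z$ \emph{band-limited} if $\sum_kp(k)e^{2\pi ik\chi}=0$ for all $\chi$ with $1/8\le|\chi|\le1/2$. Such laws exist with mean $\rho_c$ and all moments finite. To see this, take an even Schwartz probability density $f$ whose Fourier transform is supported in $(-1/8,1/8)$. Put $p(k)=f(k-\rho_c)$ and use Poisson summation.

\begin{theorem}
Theorem \ref{main} remains true if the $\xi(x)$ are independent, with a fixed band-limited law of mean $\rho_c$ and finite variance.
\end{theorem}

\begin{proof}
Let $\xi_n$ be the restriction of $\xi$ to $V_n$. We first show that its class is uniform. Every character of the group of classes has the form $\eta\mapsto\exp(2\pi i\sum_x\chi(x)\eta(x))$, where $\chi$ vanishes outside $V_n$, $|\chi|\le1/2$, and $\Delta\chi$ is an integer on $V_n$. If $|\chi|<1/8$ everywhere, then $|\Delta\chi|<1$. In that case $\chi$ is harmonic in $V_n$, and hence zero. So every non-trivial character has expectation zero at $\xi_n$, and the class is uniform.

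Apart from this and local convergence, the law of $\xi_n$ was used only in \eqref{gdec}. There the terms $\bar A'-\E\bar A+\dv J'$ are now replaced by $\xi-\rho_c$. This field satisfies $\|P^j(\xi-\rho_c)\|_2\le C/\sqrt{j+1}$, with $C$ depending on its variance. In the proof of Proposition \ref{shape} it is treated like $\zeta-\eps$. The same $L^2$ bound controls its contribution to the last term of \eqref{top}.
\end{proof}

\section{Appendix}

We prove Lemma \ref{tails}. Let $e=\{0,y\}$. The path $\omega$ from $0$ to infinity in $\T$ is an infinite loop-erased random walk. By Wilson's algorithm \cite{LP}, the path from $y$ to $\omega$ is the loop erasure of an independent simple random walk $S$, started at $y$ and stopped when it hits $\omega$.

Let $M_r$ be the number of steps of $\omega$ until it first leaves the Euclidean ball $\mathcal B_r$ of radius $r$ around $0$. Let $\Es(r)$ be the probability that the unstopped walk $S$ leaves $\mathcal B_r$ without hitting $\omega[0,M_r]$. We use two known facts.
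\begin{itemize}
\item[(i)] $\Es(r)=r^{-3/4+o(1)}$. See \cite{Ma} and \cite[Section 3.2]{BM}; the exponent goes back to Kenyon \cite{Ke}.
\item[(ii)] For each $\delta>0$, the probability that $M_r\notin[r^{5/4-\delta},r^{5/4+\delta}]$ decays faster than any power of $r$. This follows from $\E M_r=r^{5/4+o(1)}$ and the tail bounds for the infinite walk in \cite[Sections 5 and 6]{BM}.
\end{itemize}
The reflection that exchanges $0$ and $y$ preserves the law of $\T$ and exchanges the two arms of $\Gamma_e$. So each estimate below may be checked on whichever arm is more convenient.

\begin{proof}[Proof of Lemma \ref{tails}]
a) If $\diam\Gamma_e>r$, then one of the arms reaches a distance greater than $r/2-1$ from its starting point. If the arm from $y$ does so, then $S$ leaves $\mathcal B_{r/2-3}$ before it hits $\omega$. The probability is therefore at most $2\Es(r/2-3)$.

c) Suppose that $\diam\Gamma_e>r$ and $|\Gamma_e|<r^{5/4-\delta}$. Then one of the arms covers the distance $r/2-1$ in fewer than $r^{5/4-\delta}$ steps. This has probability at most $2\,\Pp(M_{r/2-1}<r^{5/4-\delta})$, which is negligible by (ii). On the rest of the event $\{\diam\Gamma_e>r\}$ we have $|\Gamma_e|^{-1}\le r^{-5/4+\delta}$, and a) applies.

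b) For the upper bound take $s=r^{4/5-\delta}$. If $|\Gamma_e|\ge r$ and $\diam\Gamma_e\le s$, then one of the arms makes at least $(r-1)/2$ steps within distance $s$ of its starting point. Hence
\[
\Pp(|\Gamma_e|\ge r)\le\Pp(\diam\Gamma_e>s)+2\,\Pp\big(M_s\ge(r-1)/2\big)\le s^{-3/4+o(1)}.
\]

For the lower bound take $s=r^{4/5+\delta}$. With probability $\Es(2s)$, the unstopped walk $S$ leaves $\mathcal B_{2s}$ without hitting $\omega[0,M_{2s}]$. From there, with conditional probability at least $c$, it makes a circuit around $\mathcal B_s$ before it returns to $\mathcal B_s$. Such a circuit intersects $\omega$. On this event, the first point of $\omega$ visited by $S$ has index at least $M_s$. So $e\notin\T$ and $|\Gamma_e|>M_s$. Therefore
\[
\Pp(|\Gamma_e|\ge r)\ge c\Es(2s)-\Pp(M_s<r)=s^{-3/4+o(1)}.
\]
Letting $\delta\to0$ proves b).
\end{proof}

\end{document}
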